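\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\wtO}{\widetilde O}
\newcommand{\In}{\mathrm{in}}
\newcommand{\Out}{\mathrm{out}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\imb}{\operatorname{imb}}
\newcommand{\spl}{\operatorname{split}}

\title{Semi-Streaming Approximation of Vertex-Capacitated\\
Flows and Vertex Cuts in $n^{o(1)}$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When an undirected graph has edge capacities, one pass and near-linear
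space suffice to approximate its maximum flow value. When the capacities
are on the vertices, the known algorithms with near-linear space make
polynomially many passes, even for a constant-factor approximation. We
show that polynomially many passes are not needed. A deterministic
algorithm for insertion-only streams finds an integral flow and a vertex
cut whose values differ by a factor of at most $1+\eps$. It makes
$2^{O(\sqrt{\log n})}\eps^{-4}$ passes and stores $O(n\log^3n)$ words.
In particular, it finds a nearly largest family of vertex-disjoint paths.

The algorithm keeps multiplicative weights on the edges, represented by
repetition counts of $O(n)$ elementary updates. It first solves a
relaxation in which a small amount of flow may jump between vertices of
the same class. Contracting the classes leaves no long simple path, so the
number of updates does not depend on the lengths of the flow paths. A
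stored sparse subgraph then absorbs the jumps. The classes and the subgraph
are constructed level by level with the same relaxation, and no
approximation loss passes from one level to the next.
\end{abstract}

\section{Introduction}
Consider a simple undirected graph $G=(V,E)$ with $n\ge2$ vertices and
$m$ edges. Each vertex $v$ has a positive integer capacity
$u_v\le n^{O(1)}$. For $S,T\subseteq V$, let $\mathcal P$ be the set of
paths from $S$ to $T$. An \emph{$S$--$T$ flow} is a feasible solution of
\[
\begin{aligned}
 \max\quad&\sum_{P\in\mathcal P}f_P\\
 \text{subject to}\quad&f_P\ge0&&(P\in\mathcal P),\\
 &\sum_{P\ni v}f_P\le u_v&&(v\in V).
\end{aligned}
\]
An \emph{$S$--$T$ cut} is a vertex set that meets every path in
$\mathcal P$. The largest flow value equals the smallest cut capacity, and
an integral flow attains it. For unit capacities this is Menger's theorem.

The edges are given as a stream in an arbitrary order, without deletions.
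An algorithm may read the stream several times, and each reading is a
\emph{pass}. It is a \emph{semi-streaming} algorithm if it stores
$\wtO(n)$ words.\footnote{Words have $O(\log n)$ bits, and $\wtO$
suppresses powers of $\log n$.} The capacities and the sets $S,T$ fit in
this memory.

For edge capacities, a cut sparsifier built in one pass approximates every
flow value~\cite{AhnGuhaSparsify}. Vertex capacities behave differently.
Bipartite matching is the special case in which $S$ and $T$ are the two
sides of the graph, and a single semi-streaming pass cannot beat the factor
$1/2$ for finding a matching~\cite{AssadiJiangXiang}. The usual remedy is
to split every vertex and solve a directed flow or matching problem. This
discards the symmetry of the input and costs polynomially many passes.

Long paths are the main obstacle to using approximate methods instead. A
$(1-\delta)$-approximate matching takes only $\wtO(1/\delta)$
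passes~\cite{AJJST}, but in the split graph it may lose $\delta n$ paths.
If the optimum is $k$, we need $\delta<k/n$. The pass count then grows with
$n/k$, the possible average length of the paths.

\subsection{Our results}
We remove the dependence on path length and obtain a subpolynomial number
of passes.

\begin{theorem}[Semi-streaming vertex flows and cuts]\label{thm:main}
There is a deterministic polynomial-time algorithm that, given
$G,u,S,T$ and $0<\eps\le1$, makes $2^{O(\sqrt{\log n})}\eps^{-4}$ passes
and stores $O(n\log^3n)$ words. It returns an integral $S$--$T$ flow of
some value $F$ and an $S$--$T$ cut of capacity at most $(1+\eps)F$.
\end{theorem}

The flow is returned as a list of the edges it uses, with directions and
amounts. The two outputs certify each other: each is within a factor
$1+\eps$ of optimal. The memory bound depends on neither $\eps$ nor $F$.

\begin{corollary}[Disjoint paths and separators]\label{cor:menger}
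Let $s,t$ be distinct nonadjacent vertices. Within the bounds of
Theorem~\ref{thm:main}, one can find $F$ internally vertex-disjoint
$s$--$t$ paths, for some $F$, together with at most $(1+\eps)F$ other
vertices whose removal separates $s$ from $t$.
\end{corollary}

Some dependence of the pass count on $\eps$ is unavoidable. Already for
bipartite matching, no constant number $p$ of semi-streaming passes gives a
constant ratio above $1-3^{-p}$~\cite[Theorem~1]{LiuNaiduNguyenSundaresan}.

\subsection{Main ideas}
Our starting point is Alipour's estimator for the Held--Karp
bound~\cite{Alipour}. It runs multiplicative weights without a weight
vector: a repeated update is stored once, with a count, and the weight of
an edge is recomputed when the edge is read. That algorithm searches for
cuts in sparsifiers, which do not preserve vertex cuts. We keep its
representation of the weights and supply a different search.

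\emph{Count the updates.} Each of our updates is a sum of elementary
updates from a fixed list of length $O(n)$. One counter per list entry
determines all edge weights. The record therefore does not grow with the
number of passes. This matters because our pass count is not
polylogarithmic.

\emph{Let the flow jump inside classes.} We partition $V$ into classes so
that the contracted graph has no long simple path. Conservation is
required exactly for each class, and up to $\delta u_v$ at each vertex
$v$. An imbalance between classes can then be removed along a short path.
As a result, the error is small at \emph{every} vertex after few passes.

\emph{Pay for jumps with a stored subgraph.} A sparse subgraph $H$
certifies that no small vertex cut splits the classes by much. Jumps
therefore carry only a $\delta\cdot n^{o(1)}$ fraction of the capacity of
any cut of $H$. We build the classes in levels, using relaxed flows for the
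earlier levels. The quality of those levels determines how small $\delta$
must be. It does not affect the quality of the next level.

\subsection{Related work}
Table~\ref{tab:comparison} lists the streaming bounds known to us. We know
of no earlier semi-streaming algorithm that achieves a constant factor in
$n^{o(1)}$ passes, even with randomization and unit capacities.

\begin{table}[htb]
\caption{Vertex-capacitated flow in streams. Here $k$ is an upper bound on
the optimum. Rows two to four use the standard reduction to bipartite
matching. Row four is obtained by inserting the $n^{1/3+o(1)}$-pass
reachability algorithm of~\cite{HLMT} into the augmentation step
of~\cite{AJJST}.}
\label{tab:comparison}
\centering\small
\begin{tabular}{@{}lllll@{}}
\toprule
Source&Capacities&Factor&Passes&Space\\
\midrule
Sparse certificates~\cite{CKT,EGIN}&unit&exact&$1$&$\wtO(nk)$\\
Liu et al.~\cite{LSZZZ}&unit&exact&$\wtO(\sqrt m)$&$\wtO(n)$\\
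Assadi et al.~\cite{AJJST}&unit&exact&$n^{3/4+o(1)}$&$\wtO(n)$\\
\cite{AJJST} with Hoppenworth et al.~\cite{HLMT}
 &unit&exact&$n^{2/3+o(1)}$&$\wtO(n)$\\
van den Brand--Song--Weng~\cite{BSW}
 &polynomial&exact value&$\wtO(\sqrt n)$&$\wtO(n^{3/2})$\\
\midrule
This work&polynomial&$1+\eps$&$2^{O(\sqrt{\log n})}\eps^{-4}$&$\wtO(n)$\\
\bottomrule
\end{tabular}
\end{table}

The closest result in another model is due to Haeupler, Jiang, Long,
Saranurak, and Wang~\cite{HJLSW}. They approximate undirected
vertex-capacitated flows, with costs, in almost linear work and
$n^{o(1)}$ parallel depth. Their algorithm has the whole graph in memory.
Our jumps play the role of their flow shortcuts, although we need no
length-constrained expanders.

Several other ingredients are borrowed. Implicit exponential weights and
cycle cancellation appear in the matching algorithm of~\cite{AJJST}.
Routing a small residual error with a crude structure is Sherman's
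idea~\cite{Sherman}. For edge capacities, Li, Rao, and Wang~\cite{LRW}
build such a structure from the bottom up, using its finished levels.
Section~\ref{sec:hierarchy} adapts the cut-matching game of Khandekar,
Rao, and Vazirani~\cite{KRV}. As in R\"acke, Shah, and
T\"aubig~\cite{RST}, the game continues after a cut is found. Hierarchies of
vertex expanders also appear in~\cite{LongSaranurak}. The main new step is
the relaxation of Sections~\ref{sec:record} and~\ref{sec:routes}. It takes
the place of the linear congestion approximator used for edge capacities.

\emph{Organization.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:record}
optimizes linear costs from a record of counts, and
Section~\ref{sec:routes} turns this into relaxed flows and true cuts.
Section~\ref{sec:hierarchy} constructs the classes.
Section~\ref{sec:assembly} proves the main theorem.
Appendix~\ref{app:precision} treats rounding.

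\section{Preliminaries}\label{sec:prelim}
For a vertex vector $a$ and a set $X$, put $a(X):=\sum_{v\in X}a_v$. A
\emph{separation} of a graph is a partition $(A,C,B)$ of its vertices with
no edge between $A$ and $B$. Parts may be empty. A separation of a graph
is also a separation of each spanning subgraph.

Suppose the vertices are partitioned into \emph{classes}, and let $Q(v)$
be the class of $v$. The \emph{quotient} is obtained by identifying the
vertices of each class, keeping loops and parallel edges. A class need not
induce a connected subgraph.

\subsection{Multiplicative weights}
We use the regret bound for the Hedge algorithm in the following form.

\begin{proposition}[{\cite{FreundSchapire}; see \cite[Section~2]{AHK}}]
\label{prop:hedge}
Let $0<\tau<1$, $\beta>0$, and $I\ge16\tau^{-2}\ln(2d)$. For
$t=1,\ldots,I$, let $p_t$ be the distribution on $d$ experts given by
\[
 p_t(e)\propto\exp\Bigl(-\frac{\tau}{4\beta}\sum_{t'<t}g_{t'}(e)\Bigr).
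\]
The loss vector $g_t\in[-\beta,\beta]^d$ may depend on $p_t$. Then
\[
 \frac1I\sum_t\langle g_t,p_t\rangle
 \le\min_e\frac1I\sum_tg_t(e)+\tau\beta .
\]
The inequality remains true if each $p_t$ on its left side is changed by at
most $\tau/2$ in the $\ell_1$ norm.
\end{proposition}

The standard bound has error $\tau\beta/2$ for these parameters. The
permitted change contributes at most another $\tau\beta/2$.

\subsection{Arithmetic}
We may assume $\eps\ge1/(u(V)+1)$, since at that accuracy the two integer
values in Theorem~\ref{thm:main} coincide. All accuracy parameters below
are then at least $n^{-O(1)}$. The main text treats the distributions $p_t$
as exact. Appendix~\ref{app:precision} rounds them within the tolerance of
Proposition~\ref{prop:hedge} and bounds the lengths of all numbers.

\section{Balanced flows from a record of counts}\label{sec:record}

\subsection{Networks, prices, and storage}
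A \emph{network} $\Gamma$ is a digraph without loops on $O(n)$ vertices,
with positive integer vertex capacities $u$ and a partition into classes.
Its total capacity $u(\Gamma)$ is $n^{O(1)}$. Its $O(n^2)$ arcs can be
listed in one pass. We say that $\Gamma$ has \emph{length} at most $\ell$
if every simple directed path or cycle of its quotient has at most $\ell$
nodes. A \emph{class cycle} is a set of arcs that forms a simple directed
cycle, possibly a loop, in the quotient.

For a nonnegative arc vector $x$, let $\In_v(x)$ and $\Out_v(x)$ be the
amounts entering and leaving $v$. For a class $Q$, let $\In_Q$ and
$\Out_Q$ be their sums over $v\in Q$. The vector is \emph{balanced} if
$\In_Q(x)=\Out_Q(x)$ for every class.

A \emph{price vector} $c$ has two entries $c_v^{\In},c_v^{\Out}$ for each
vertex. It defines
\[
 c(vw):=c_v^{\Out}+c_w^{\In},\qquad
 c(x):=\sum_{vw}c(vw)x_{vw},\qquad
 \langle u,c\rangle:=\sum_vu_v(c_v^{\In}+c_v^{\Out}).
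\]
Cost and balance depend on $x$ only through the numbers $\In_v(x)$ and
$\Out_v(x)$. This permits the following standard compression, also used
in~\cite{AJJST}.

\begin{lemma}[Sparse storage]\label{lem:forest}
Suppose $x$ is presented as a sequence of nonnegative increments to single
arcs. In $O(n)$ words, one can maintain a nonnegative vector on $O(n)$
arcs with the same entering and leaving amounts at every vertex.
\end{lemma}
\begin{proof}
View arc $vw$ as an edge between a tail copy of $v$ and a head copy of
$w$. Keep the support a forest in this bipartite graph. If an increment
closes a cycle, alternately raise and lower the edges of that cycle by a
common amount until one of them vanishes. The total at each copy is
unchanged.
\end{proof}

\subsection{Minimizing a linear cost}
Put $\rho:=\lceil\log_2u(\Gamma)\rceil+1=O(\log n)$. The next theorem
finds a cheap balanced vector and a dual certificate. It may exceed the
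capacities by the factor $\rho$; Section~\ref{sec:routes} removes this
excess.

\begin{theorem}[Linear costs]\label{thm:linear}
Let $\Gamma$ have length at most $\ell$, let $0<\sigma<1$, and let $c$
satisfy $\sum_vu_v\max\{|c_v^{\In}|,|c_v^{\Out}|\}\le1$. Using
$O(\ell^4\sigma^{-2}\log n)$ passes and $O(n\log n)$ words, one can find a
balanced $x\ge0$ and a price vector $y\ge0$ such that
\begin{enumerate}
\item[(i)] $\In_v(x),\Out_v(x)\le\rho u_v$ for every $v$;
\item[(ii)] every class cycle has nonnegative cost under $c+y$;
\item[(iii)] $c(x)\le-\langle u,y\rangle+\sigma$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Price scales.}
Let $\gamma_v$ be the least number $2^j$, $j\in\mathbb Z$, that is at least
$\max\{|c_v^{\In}|,|c_v^{\Out}|,1/u(\Gamma)\}$. These numbers lie in
$[1/u(\Gamma),1]$, so they take at most $\rho$ values. Also
\begin{equation}\label{eq:scales}
 \sum_vu_v\gamma_v\le4 .
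\end{equation}
We handle each value $\gamma$ separately, with all values sharing their
passes. Set
\[
 V_\gamma:=\{v:\gamma_v=\gamma\},\qquad
 N:=2\ell\,u(V_\gamma),\qquad M:=2\ell\gamma .
\]
Call an arc $vw$ \emph{allowed} if $\gamma_v,\gamma_w\le\gamma$. Its cost
has absolute value at most $2\gamma$. For a vector $x\ge0$ on the allowed
arcs, define
\[
\begin{aligned}
 \exc(x)&:=\sum_v\bigl[(\In_v(x)-u_v)_++(\Out_v(x)-u_v)_+\bigr],\\
 \imb(x)&:=\sum_Q|\Out_Q(x)-\In_Q(x)|,\\
 \Psi(x)&:=c(x)+M\bigl(\exc(x)+\imb(x)\bigr).
\end{aligned}
\]
The function $\Psi$ is convex.

\emph{Updates.}
Run Proposition~\ref{prop:hedge} with $\beta=5M$ and
$\tau=\sigma/(80\ell^2)$. The experts are the allowed arcs and one idle
expert whose loss is always zero. At step $t$, let $x_t$ be $Np_t$
restricted to the arcs. Put $y_{t,v}^{\In}:=M$ if $\In_v(x_t)>u_v$, and
zero otherwise. Define $y_{t,v}^{\Out}$ in the same way. Put
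$\pi_{t,Q}:=M\operatorname{sign}(\Out_Q(x_t)-\In_Q(x_t))$. The loss of an
arc is
\[
 g_t(vw):=c(vw)+y_t(vw)+\pi_{t,Q(v)}-\pi_{t,Q(w)} .
\]
Its absolute value is at most $2\gamma+4M\le5M$. By these definitions,
$\Psi(x_t)=\langle g_t,x_t\rangle-\langle u,y_t\rangle$.

Use bars for averages over the steps. Let $-\nu$ be the least average
loss of an expert; the idle expert shows that $\nu\ge0$. Since
$N\tau\beta=\sigma\gamma u(V_\gamma)/4$, convexity and the regret bound
give
\begin{equation}\label{eq:inner}
 \Psi(\bar x)\le-N\nu-\langle u,\bar y\rangle
 +\tfrac14\sigma\gamma\,u(V_\gamma).
\end{equation}

\emph{The record.}
Let $k_v^{\In}$ and $k_v^{\Out}$ count the steps so far in which the
corresponding entry of $y_t$ was $M$. Let $k_Q$ be the sum of the signs
used so far for class $Q$. After $t$ steps, arc $vw$ has accumulated loss
\begin{equation}\label{eq:record}
 t\,c(vw)+M\bigl(k_v^{\Out}+k_w^{\In}+k_{Q(v)}-k_{Q(w)}\bigr).
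\end{equation}
Thus $O(n)$ counters give the weight of any arc when it is read. One pass
finds the total weight. A second pass finds the entering and leaving
amounts of $x_t$ and adds $x_t$ to the structure of
Lemma~\ref{lem:forest}. One pass after the last step finds $\nu$. From now
on, $\bar x$ denotes the stored sparse vector, which has the same value of
$\Psi$.

\emph{Repair.}
Decrease the arcs at overloaded vertices until all entering and leaving
amounts respect the capacities. The total decrease is at most
$\exc(\bar x)$, so the imbalance becomes at most
$\imb(\bar x)+2\exc(\bar x)$. In the quotient, decompose the remaining
vector into simple cycles and simple paths, where the paths have total
amount equal to half the imbalance. Delete the paths and call the result
$x^\gamma$. It is balanced and respects the capacities. Each deleted path
has at most $\ell-1$ arcs, so
\begin{equation}\label{eq:repair}
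 c(x^\gamma)\le c(\bar x)+2\gamma\exc(\bar x)
 +2\gamma(\ell-1)\bigl(\tfrac12\imb(\bar x)+\exc(\bar x)\bigr)
 \le\Psi(\bar x).
\end{equation}

\emph{Combining the scales.}
Obtain $y^\gamma$ from $\bar y$ by adding $\ell\nu$ to both entries of
every vertex in $V_\gamma$. Then
$\langle u,y^\gamma\rangle=\langle u,\bar y\rangle+N\nu$. Return
$x:=\sum_\gamma x^\gamma$ and $y:=\sum_\gamma y^\gamma$. There are at most
$\rho$ terms, which proves (i). Summing \eqref{eq:inner} and
\eqref{eq:repair} over the scales and using \eqref{eq:scales} proves (iii).

For (ii), take a class cycle and let $\gamma$ be the largest scale of an
endpoint of its arcs. All its arcs are allowed at that scale, and each has
average loss at least $-\nu$. The terms $\bar\pi$ cancel around the cycle.
Its cost under $c+\bar y$ is therefore at least $-\ell\nu$. Some endpoint
lies in $V_\gamma$ and contributes a further $\ell\nu$ under $y^\gamma$.
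The other scales add nonnegative prices.
\end{proof}

\section{Relaxed flows and true cuts}\label{sec:routes}
A second use of multiplicative weights enforces approximate conservation
at each vertex. It has only $O(n)$ experts, so its weights are stored
explicitly.

\subsection{Conservation at every vertex}
\begin{theorem}[A near-circulation or a cut]\label{thm:circulation}
Let $\Gamma$ have length at most $\ell$, let $*$ be one of its vertices,
and let $0<\delta\le1/2$. Using $O(\ell^4\delta^{-4}\log^4n)$ passes and
$O(n\log n)$ words, one can find one of the following.
\begin{enumerate}
\item[(a)] A balanced $x\ge0$ on $O(n)$ arcs with
$\In_*(x)\ge(1-\delta)u_*$ and, for every $v$,
\[
 \In_v(x),\Out_v(x)\le u_v,\qquad|\In_v(x)-\Out_v(x)|\le\delta u_v .
\]
\item[(b)] A vertex set $C\not\ni*$ with $u(C)<u_*$ that meets every
directed cycle through $*$.
\end{enumerate}
\end{theorem}

\begin{proof}
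Put $\sigma:=\delta/8$. The experts are the following affine functions of
$x$, called \emph{violations}:
\[
 \frac{\In_v}{u_v}-1,\qquad\frac{\In_v-\Out_v}{u_v},\qquad
 \frac{\Out_v-\In_v}{u_v}\quad\text{for each }v,\qquad\text{and}\qquad
 1-\frac{\In_*}{u_*}.
\]
Given weights on the experts, divide each weight by the capacity in its
denominator. Call the results $\lambda_v$, $q_v^+$, $q_v^-$, and $\mu$,
in the order above, and put $q_v:=q_v^+-q_v^-$. The weighted sum of the
violations is
\begin{equation}\label{eq:weighted}
 c(x)-\sum_vu_v\lambda_v+\mu u_*,
 \qquad\text{where }c_v^{\In}:=\lambda_v+q_v-\mu[v=*],\quad
 c_v^{\Out}:=-q_v .
\end{equation}
The weights sum to at most one, so $c$ meets the hypothesis of
Theorem~\ref{thm:linear}. At each step, apply that theorem to obtain
$(x,y)$. If \eqref{eq:weighted} exceeds $\sigma$, stop. Otherwise give each
expert the negative of its violation as a loss. By part (i), the losses lie
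in $[-\rho,\rho]$. We use Proposition~\ref{prop:hedge} with $\beta=\rho$
and $\tau=\sigma/\rho$, so there are $O(\delta^{-2}\log^3n)$ steps.

\emph{No step stops.}
By the regret bound, every violation of the average of the vectors $x$ is
at most $2\sigma$. In particular, its entering and leaving amounts are at
most $(1+4\sigma)u_v$. Multiply it by $1-4\sigma$. The result satisfies
(a), because $(1-4\sigma)(1-2\sigma)\ge1-\delta$.
Lemma~\ref{lem:forest} keeps it sparse.

\emph{Some step stops.}
At that step, part (iii) gives
\begin{equation}\label{eq:certificate}
 \sum_vu_v\bigl(\lambda_v+y_v^{\In}+y_v^{\Out}\bigr)<\mu u_* .
\end{equation}
By part (ii), the quotient has no negative cycle under $c+y$. Starting
from zero labels, $\ell$ passes of Bellman--Ford find labels $\pi$ with
$\pi_{Q(w)}\le\pi_{Q(v)}+(c+y)(vw)$ for every arc $vw$. Set
\[
 \varphi_v^-:=\pi_{Q(v)}-q_v-\lambda_v-y_v^{\In},\qquad
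 \varphi_v^+:=\pi_{Q(v)}-q_v+y_v^{\Out}.
\]
The inequality for arc $vw$ becomes
\begin{equation}\label{eq:intervals}
 \varphi_w^-+\mu[w=*]\le\varphi_v^+ .
\end{equation}
Let $J_v:=[\varphi_v^-,\varphi_v^+)$ and
$J:=[\varphi_*^+,\varphi_*^-+\mu)$. Inequality~\eqref{eq:certificate} says
that $\sum_{v\ne*}u_v|J_v|<u_*(\mu-|J_*|)$. Hence $J$ has positive length
$\mu-|J_*|$. By averaging, there is a $\theta\in J$ for which
$C:=\{v\ne*:\theta\in J_v\}$ has $u(C)<u_*$. Sorting the interval ends
finds such a $\theta$.

Consider a directed cycle $*,v_1,\ldots,v_j,*$. Its last arc and
\eqref{eq:intervals} give $\varphi_{v_j}^+>\theta$. Let $v_i$ be the first
of $v_1,\ldots,v_j$ with $\varphi_{v_i}^+>\theta$. Its predecessor, which
may be $*$, has $\varphi^+\le\theta$. Thus $\varphi_{v_i}^-\le\theta$ by
\eqref{eq:intervals}, and $v_i\in C$. This is (b).
\end{proof}

\subsection{Routes in an undirected graph}
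In an undirected graph with classes, a \emph{route} is a sequence of
distinct vertices. Each consecutive pair is designated either as a
\emph{step}, along an edge, or as a \emph{jump}, within a class. For
supplies $a\ge0$, demands $b\ge0$, and capacities $u'$, the \emph{cost} of
a separation $(A,C,B)$ is $u'(C)+a(B)+b(A)$.

\begin{proposition}[Routes and a separation]\label{prop:routes}
Let $G'$ be an induced subgraph of $G$ with polynomially bounded integer
vectors $u'\ge1$ and $a,b\ge0$. Suppose its vertices are partitioned so
that every simple path of the quotient has at most $h$ nodes. Let
$0<\delta\le1/2$. Using $O(h^4\delta^{-4}\log^5n)$ passes and $O(n\log n)$
words, one can find a separation of $G'$, of some cost $k$, and $O(n)$
weighted routes of total weight at least $(1-\delta)k$. For every vertex
$v$:
\begin{enumerate}
\item[(i)] the routes starting at $v$, ending at $v$, and containing $v$
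have weight at most $a_v$, $b_v$, and $u'_v$, respectively;
\item[(ii)] the routes with a jump at $v$ have weight at most
$\delta u'_v$.
\end{enumerate}
The steps use $O(n)$ distinct edges. The routes can be listed one at a time
in $O(n)$ words.
\end{proposition}

\begin{proof}
Replace each edge by two opposite arcs, and add a vertex $*$ of capacity
$F$. If $a_v>0$, add a vertex $v^{\mathrm s}$ of capacity $a_v$ and arcs
$*\to v^{\mathrm s}\to v$. If $b_v>0$, add a vertex $v^{\mathrm t}$ of
capacity $b_v$ and arcs $v\to v^{\mathrm t}\to*$. Each new vertex is a
class by itself. After $*$ is removed, the other new vertices are pendant.
The network therefore has length at most $2(h+2)+1$.

Apply Theorem~\ref{thm:circulation} for integer values of $F$, regarding
$F=0$ as outcome (a) with $x=0$. The value $F=2a(V(G'))+1$ must give
outcome (b), since a vector as in (a) has
$\In_*=\Out_*\le a(V(G'))$. Bisection finds an $F$ with outcome (a) for
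which $F+1$ has outcome (b). No monotonicity is needed.

Outcome (b) is a set $\widehat C$ of capacity at most $F$. Put
$C:=\widehat C\cap V(G')$. Let $A$ be the union of the components of
$G'-C$ that contain a vertex $v$ with $a_v>0$ and
$v^{\mathrm s}\notin\widehat C$, and let $B$ be the rest. One union--find
pass computes these sets. If $v\in B$ has a supply, then
$v^{\mathrm s}\in\widehat C$. If $v\in A$ has a demand, then
$v^{\mathrm t}\in\widehat C$, because $\widehat C$ meets every cycle
through $*$. So the separation has cost $k\le F$.

Now take the vector $x$ from outcome (a). It is balanced. Within each
class, we can therefore add jump arcs greedily from vertices with
$\In_v>\Out_v$ to vertices with $\In_v<\Out_v$ until conservation is exact.
This adds $O(n)$ arcs. The jumps at $v$ carry
$|\In_v-\Out_v|\le\delta u'_v$, and the amount through $v$ is
$\max\{\In_v,\Out_v\}\le u'_v$. Decompose this circulation into $O(n)$
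simple cycles. Those through $*$ have total weight at least
$(1-\delta)F$. Removing the new vertices from them gives the routes.
\end{proof}

We will use part (ii) in the following form. Let $A,B$ be disjoint vertex
sets and let $Q$ be a class. The routes that jump between $Q\cap A$ and
$Q\cap B$ have weight at most
\begin{equation}\label{eq:jumps}
 \delta\min\{u'(Q\cap A),u'(Q\cap B)\}.
\end{equation}

\section{Building the hierarchy}\label{sec:hierarchy}
We need classes that have a quotient without long paths and also make the
sum of \eqref{eq:jumps} small. In this section all capacities are powers of
two. This assumption is used only to keep numbers short, and
Section~\ref{sec:assembly} removes it. Fix
\begin{equation}\label{eq:parameters}
\begin{gathered}
 r:=\lfloor\sqrt{\log_2u(V)}\rfloor+1,\qquad K:=8\ln n,\qquad
 R:=\lceil256K\ln(4n\,u(V)^4)\rceil,\\
 \kappa:=2^rR,\qquad\alpha:=R\kappa .
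\end{gathered}
\end{equation}
Let $\delta_0$ be the largest number $2^{-j}$ that is at most
$1/(4\kappa^2(2+r\alpha))$. Then $R=O(\log^2n)$, and $\kappa$, $\alpha$,
and $1/\delta_0$ are all $2^{O(\sqrt{\log n})}$.

\subsection{Levels and classes}
For a set $Q$ and disjoint sets $A,B$, write
$\spl(Q;A,B):=\min\{u(Q\cap A),u(Q\cap B)\}$.

\begin{definition}[Hierarchy]\label{def:hierarchy}
A spanning subgraph $H$ of $G$ \emph{links $X$ along $Y$} if every
separation $(A,C,B)$ of $H$ satisfies
\[
 \sum_P\spl(X\cap P;A,B)\le\alpha\,u(C),
\]
where $P$ ranges over the components of $G-Y$. A \emph{hierarchy of height
$i$} consists of sets $X_0=V,X_1,\ldots,X_i$ and a spanning subgraph $H$
that links $X_j$ along $X_{j+1}$ for every $j<i$.
\end{definition}

The sets need not be nested. Adding edges of $G$ to $H$ preserves a
hierarchy. The \emph{level} of a vertex is the largest $j$ for which it
lies in $X_j$. For any $Y\subseteq V$, define the \emph{classes of $G-Y$}
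as follows. Two vertices share a class if they have the same level $j$ and
are joined in $G-Y$ by a path whose vertices have level at most $j$. One
pass with $i+1$ union--find structures computes these classes.

\begin{lemma}[Properties of the classes]\label{lem:classes}
For a hierarchy of height $i$ and any $Y\subseteq V$, the classes of $G-Y$
have the following properties.
\begin{enumerate}
\item[(i)] Every simple path of the quotient has fewer than $2^{i+1}$
nodes.
\item[(ii)] For every separation $(A,C,B)$ of $H$, the sum of
$\spl(Q;A,B)$ over the classes $Q$ of level less than $i$ is at most
$i\alpha\,u(C)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is the usual bound on path length in terms of
treedepth~\cite{NO}. Let $G_j$ be the subgraph of $G-Y$ induced by the
levels up to $j$. Consider a simple quotient path whose classes have level
at most $j$. Each of these classes lies in one component of $G_j$, and
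adjacent classes lie in the same component. A component contains at most
one class of level $j$. Removing that class leaves at most two paths on
lower levels. By induction, the path has at most $2^{j+1}-1$ nodes.

For (ii), a class of level $j<i$ lies in $X_j$. It also lies in one
component of $G-X_{j+1}$, because $G_j$ avoids $X_{j+1}$. The function
$\spl(\cdot\,;A,B)$ is monotone and is superadditive on disjoint sets.
Hence each level $j<i$ contributes at most $\alpha\,u(C)$.
\end{proof}

\subsection{One round}\label{sec:round}
Fix a hierarchy of height $i<r$, and put $X:=X_i$. We construct the next
set in at most $R$ rounds. The state consists of a deleted set $Y$,
initially empty, and an $X\times X$ matrix $W$, initially the identity.
Each round multiplies $W$ on the left by a sparse matrix, and only these
factors are stored. Let $z_v$ be row $v$ of $W$.

Call a pair of vertices of $X\setminus Y$ \emph{live} if both lie in the
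same component of $G-Y$. The potential is
\[
 \Phi:=\sum_{\{v,w\}\text{ live}}u_vu_w\|z_v-z_w\|^2,
\]
with the Euclidean norm. Initially $\Phi\le u(V)^2$. We stop as soon as
\begin{equation}\label{eq:stop}
 \Phi\le\frac1{4n\,u(V)^2}.
\end{equation}
Any row of $W$ can be recomputed from the factors, so this test needs only
the components of $G-Y$. Each round begins by projecting the rows to a
line.

\begin{lemma}[Projection]\label{lem:projection}
If $\Phi>0$, one can find deterministically, in polynomial time and without
a pass, numbers $(\xi_v)_{v\in X}$ such that
\[
 (\xi_v-\xi_w)^2\le K\|z_v-z_w\|^2\ \text{ for all }v,w,\qquad
 \Phi_\xi:=\sum_{\{v,w\}\text{ live}}u_vu_w(\xi_v-\xi_w)^2\ge\frac\Phi4 .
\]
\end{lemma}
\begin{proof}
Take $\xi=W\chi$ for a sign vector $\chi\in\{-1,1\}^X$, and define
\[
 \mathcal E(\chi):=\frac{\Phi_\xi}{\Phi}
 -2ne^{-K}\sum_{\{v,w\}:\,z_v\ne z_w}
 \cosh\Bigl(\sqrt K\,\frac{\xi_v-\xi_w}{\|z_v-z_w\|}\Bigr).
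\]
For uniform signs, the first term has mean one and each hyperbolic cosine
has mean at most $e^{K/2}$. Thus $\mathcal E$ has mean at least
$1-n^3e^{-K/2}\ge1/2$. Its conditional means are explicit, since
$\cosh(s+\sum_jt_j\chi_j)$ has mean $\cosh(s)\prod_j\cosh(t_j)$. Fix the
signs one at a time, evaluating conditional means to within $1/(8n)$ and
taking the larger. This gives $\mathcal E(\chi)\ge1/4$, and hence
$\Phi_\xi\ge\Phi/4$.

Cauchy--Schwarz gives $\Phi_\xi\le n\Phi$. A pair violating the first
inequality would subtract more than $n$ and make $\mathcal E(\chi)$
negative. So there is no such pair.
\end{proof}

A round has four steps.

\emph{Step 1: choose sources and sinks.}
Compute $\xi$. For each component $P$ of $G-Y$ that meets $X$, put
$U_P:=u(X\cap P)$, and let $\theta_P$ be a $u$-weighted median of $\xi$ on
$X\cap P$. Consider the vertices of $X\cap P$ strictly below $\theta_P$
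and those strictly above it. Let $S_P$ be the side with the larger sum of
$u_v(\xi_v-\theta_P)^2$, and put $T_P:=(X\cap P)\setminus S_P$. Then
$u(S_P)\le U_P/2$, and
\begin{equation}\label{eq:far}
 K\|z_v-z_w\|^2\ge(\xi_v-\theta_P)^2\qquad(v\in S_P,\ w\in T_P).
\end{equation}
Set $a_v:=u_v$ on the sets $S_P$ and $b_v:=2u_v$ on the sets $T_P$. All
other supplies and demands are zero.

\emph{Step 2: route.}
Apply Proposition~\ref{prop:routes} to $G-Y$ and its classes, with
$u'=\kappa u$ and $\delta=\delta_0$. Add the edges used by steps to $H$.
Let $(A,C,B)$ be the separation. If its cost within a component $P$ exceeds
$a(P)$, move all of $P$ to $B$. This lowers the cost within $P$ to $a(P)$.
The routes still weigh at least $(1-\delta_0)k$ for the new cost $k$, and
$k\le u(X)/2$. Every component that meets $X$ now satisfies
$\kappa u(C\cap P)+2u(T_P\cap A)\le U_P/2$. Since $\kappa\ge2$, we get
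\begin{equation}\label{eq:sides}
 u(C)\le\frac{u(X)}{2\kappa},\qquad u(T_P\cap B)\ge\frac{U_P}4 .
\end{equation}

\emph{Step 3: delete.}
Keep the routes that have both ends in $B$ and have no jump in a class of
level $i$. Let $Z$ consist of the sources $v\in B$ whose kept routes weigh
less than $u_v/2$. Discard the routes that start in $Z$, and add $C\cup Z$
to $Y$.

\emph{Step 4: mix.}
Let $\omega_{vw}=\omega_{wv}$ be half the weight of the remaining routes
with ends $v$ and $w$. Then $\sum_w\omega_{vw}\le u_v$. Replace $W$ by
$DW$, where
\[
 (Df)_v:=f_v+\frac1{2u_v}\sum_w\omega_{vw}(f_w-f_v)\qquad(v\in X).
\]

\begin{lemma}[Deleted capacity]\label{lem:deleted}
Each of the first $R$ rounds adds capacity at most $u(X)/\kappa$ to $Y$.
\end{lemma}
\begin{proof}
Let $Y$ be the set at the start of the round. By induction,
\eqref{eq:sides}, and $R\le\kappa$, we have $u(C\cup Y)\le u(X)$. A route
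that is not kept at the start of Step~3 is of one of four kinds.
\begin{itemize}
\item It meets $C$. These routes weigh at most $\kappa u(C)$.
\item It ends in $A$. These weigh at most $b(A)$.
\item It jumps at level $i$. These weigh at most $\delta_0\kappa u(X)$.
\item It is of none of these kinds. Then it starts in $A$, ends in $B$, and
jumps between $A$ and $B$ at a level below $i$.
\end{itemize}
The triple $(A,C\cup Y,B)$ is a separation of $G$, and hence of $H$. By
\eqref{eq:jumps} and Lemma~\ref{lem:classes}(ii), the last kind weighs at
most $\delta_0\kappa i\alpha\,u(X)$. Recall that
$k=\kappa u(C)+a(B)+b(A)\le u(X)$. The kept routes therefore weigh at least
\[
 a(B)-\delta_0\kappa(2+i\alpha)u(X)\ge a(B)-\frac{u(X)}{4\kappa}.
\]
They start in $B$, and no source sends more than its supply. Each $v\in Z$
falls short by more than $u_v/2$, so $u(Z)\le u(X)/(2\kappa)$. Add the
bound on $u(C)$ from \eqref{eq:sides}.
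\end{proof}

\begin{lemma}[Progress in one round]\label{lem:progress}
A round multiplies $\Phi$ by at most $1-1/(256K)$.
\end{lemma}
\begin{proof}
For a nonempty set $Q\subseteq X$ whose rows have $u$-weighted mean
$\bar z$, we have
\begin{equation}\label{eq:variance}
 \sum_{\{v,w\}\subseteq Q}u_vu_w\|z_v-z_w\|^2
 =u(Q)\sum_{v\in Q}u_v\|z_v-\bar z\|^2 .
\end{equation}
Fix a component $P$ from Step~1 and put $B':=(X\cap P\cap B)\setminus Z$.
This set contains $T_P\cap B$, so $u(B')\ge U_P/4$. Neither steps nor jumps
leave $P$. Thus every pair in $P$ with $\omega_{vw}>0$ lies in $B'$, and
the other rows of $X\cap P$ do not change. A pair in $P$ that is live after
the round lies in $A$ or in $B'$.

\emph{Separated sources.}
Let $v\in S_P\setminus B'$. Its pairs with $T_P\cap B$ cease to be live. By
\eqref{eq:far} and \eqref{eq:sides}, they contributed at least
$U_Pu_v(\xi_v-\theta_P)^2/(4K)$ to the potential.

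\emph{Mixed sources.}
The new row $v$ is a convex combination of $z_v$ and the midpoints
$(z_v+z_w)/2$, where the midpoints have coefficients $\omega_{vw}/u_v$. The
weighted mean of $B'$ is unchanged. By convexity and the parallelogram law,
$\sum_{v\in B'}u_v\|z_v-\bar z\|^2$ decreases by at least
$\frac12\sum_{\{v,w\}\subseteq B'}\omega_{vw}\|z_v-z_w\|^2$. Every pair
with positive weight joins $S_P$ to $T_P$, and each $v\in S_P\cap B'$ has
$\sum_w\omega_{vw}\ge u_v/4$. By \eqref{eq:far} and \eqref{eq:variance},
the sum over the pairs in $B'$ decreases by at least
\[
 \frac{U_P}{32K}\sum_{v\in S_P\cap B'}u_v(\xi_v-\theta_P)^2 .
\]

The two estimates concern disjoint sets of pairs. Hence the contribution of
$P$ decreases by at least
\[
 \frac{U_P}{32K}\sum_{v\in S_P}u_v(\xi_v-\theta_P)^2
 \ge\frac{U_P}{64K}\sum_{v\in X\cap P}u_v(\xi_v-\theta_P)^2
 \ge\frac1{64K}\sum_{\{v,w\}\subseteq X\cap P}u_vu_w(\xi_v-\xi_w)^2 .
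\]
The first inequality uses the choice of $S_P$. The second uses
\eqref{eq:variance} for $\xi$ and the fact that the mean minimizes the sum
of squares. Summing over $P$ gives a decrease of at least
$\Phi_\xi/(64K)\ge\Phi/(256K)$.
\end{proof}

\subsection{From rounds to a new level}
\begin{theorem}[Adding a level]\label{thm:level}
The process stops after at most $R$ rounds. Setting $X_{i+1}:=Y$ then gives
a hierarchy of height $i+1$ with $u(X_{i+1})\le2^{-r}u(X_i)$. The subgraph
$H$ gains $O(nR)$ edges.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:progress} and the choice of $R$ give \eqref{eq:stop} within
$R$ rounds. Lemma~\ref{lem:deleted} gives
$u(Y)\le Ru(X)/\kappa=2^{-r}u(X)$. Each round adds $O(n)$ edges. It remains
to show that the final $H$ links $X$ along $Y$.

Let $(A,C,B)$ be any separation of the final $H$. Let $f\in\{0,1\}^X$
indicate $X\cap B$, and write $\|f'\|_u:=\sum_{v\in X}u_v|f'_v|$ for
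$f'\in\mathbb R^X$. Consider one round and a route that survives its
Step~3 and has exactly one end in $B$. Its steps are edges of $H$. So it
meets $C$, or it jumps between $A$ and $B$ at a level below $i$. By
Proposition~\ref{prop:routes}(i), \eqref{eq:jumps}, and
Lemma~\ref{lem:classes}(ii), such routes weigh at most
\begin{equation}\label{eq:noloss}
 \kappa u(C)+\delta_0\kappa i\alpha\,u(C)\le2\kappa u(C).
\end{equation}
The matrix $D$ of that round therefore satisfies
\[
 \|f-Df\|_u\le\sum_{\{v,w\}}\omega_{vw}|f_v-f_w|\le\kappa u(C).
\]
This matrix is nonnegative and $\sum_vu_vD_{vw}=u_w$, so it does not
increase $\|\cdot\|_u$. Since $f-DWf=(f-Df)+D(f-Wf)$, induction over the
rounds gives $\|f-Wf\|_u\le R\kappa u(C)=\alpha\,u(C)$ for the final $W$.

For each component $P$ of $G-Y$ that meets $X$, choose $v_P\in X\cap P$ and
put $t_P:=(Wf)_{v_P}$. Capacities are at least one, so every
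$v\in X\cap P$ satisfies
\[
 |(Wf)_v-t_P|\le\sqrt n\,\|z_v-z_{v_P}\|\le\sqrt{n\Phi}\le\frac1{2u(V)} .
\]
The vector $f$ is zero on $A$ and one on $B$, and $|t_P|+|1-t_P|\ge1$.
Consequently,
\[
 \sum_P\spl(X\cap P;A,B)
 \le\sum_P\sum_{v\in X\cap P}u_v|f_v-t_P|
 \le\alpha\,u(C)+\tfrac12 .
\]
The left side and $\alpha\,u(C)$ are integers, so the term $\frac12$ can be
dropped.
\end{proof}

The earlier levels enter the linking bound only through
\eqref{eq:noloss}, where $\alpha$ is multiplied by $\delta_0$. This is why
one value of $\alpha$ serves every level.

\section{Algorithm and analysis}\label{sec:assembly}
Let $\widehat u_v$ be $u_v$ rounded up to a power of two.
Algorithm~\ref{alg:main} builds the hierarchy for $\widehat u$, with the
parameters \eqref{eq:parameters} computed from $\widehat u$. This part does
not depend on $S$, $T$, or $\eps$. One further call to
Proposition~\ref{prop:routes} uses the original capacities.

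\begin{algorithm}[htb]
\caption{Semi-streaming vertex flow and cut}\label{alg:main}
\begin{algorithmic}[1]
\State $X_0\gets V$, $H\gets(V,\varnothing)$
\For{$i=0,\ldots,r-1$}
 \State Compute $X_{i+1}$ and extend $H$ by Theorem~\ref{thm:level},
        using capacities $\widehat u$
\EndFor
\State Compute the classes of $G$, taking $Y=\varnothing$
\State Set $a=u$ on $S$ and $b=u$ on $T$, and both zero elsewhere
\State Let $\delta$ be the largest number $2^{-j}$ that is at most
       $\eps/(8r\alpha)$
\State Apply Proposition~\ref{prop:routes} with $u'=u$; let
       $(A_0,C_0,B_0)$ be its separation
\State Add the edges used by the steps of its routes to $H$
\State Compute an integral maximum $S$--$T$ flow of $H$ in memory
\State \Return this flow and the set $C_0\cup(S\cap B_0)\cup(T\cap A_0)$
\end{algorithmic}
\end{algorithm}

\subsection{Accuracy}
\begin{lemma}\label{lem:accuracy}
Algorithm~\ref{alg:main} returns an $S$--$T$ flow of $G$, of some value
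$F$, and an $S$--$T$ cut of $G$ of capacity at most $(1+\eps)F$.
\end{lemma}
\begin{proof}
The flow is feasible because $H$ is a subgraph of $G$. An $S$--$T$ path
that avoids the returned set would run from $A_0$ to $B_0$ outside $C_0$,
which is impossible. So that set is a cut. Its capacity is the cost $k$ of
$(A_0,C_0,B_0)$.

By Theorem~\ref{thm:level}, $\widehat u(X_r)\le2^{-r^2}\widehat u(V)<1$.
Thus $X_r$ is empty and every class has level less than $r$. Let $C$ be a
minimum $S$--$T$ cut of $H$, so $u(C)=F$. Let $A$ be the union of the
components of $H-C$ that meet $S$, and let $B$ contain the other vertices
of $H-C$. Every route starts in $S$ and ends in $T$, and its steps lie in
$H$. It therefore meets $C$ or jumps between $A$ and $B$. Use
\eqref{eq:jumps}, Lemma~\ref{lem:classes}(ii), and
$u\le\widehat u\le2u$ to obtain
\[
 (1-\delta)k\le u(C)+\delta r\alpha\,\widehat u(C)\le(1+\eps/4)F .
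\]
Since $\delta\le\eps/8$, this gives $k\le(1+\eps)F$.
\end{proof}

\subsection{Passes, memory, and running time}
Every quotient has $h\le2^{r+1}=2^{O(\sqrt{\log n})}$ by
Lemma~\ref{lem:classes}(i). The hierarchy makes at most $rR$ calls to
Proposition~\ref{prop:routes}, each with
$1/\delta_0=2^{O(\sqrt{\log n})}$. It needs $O(1)$ further passes per round
for components and classes. Its total is $2^{O(\sqrt{\log n})}$ passes. The
last call has $1/\delta=O(r\alpha/\eps)$ and takes
$2^{O(\sqrt{\log n})}\eps^{-4}$ passes.

A call to Proposition~\ref{prop:routes} occupies $O(n\log n)$ words, which
are then reused. For each route we retain its ends, its weight, and whether
it jumps at the top level. The graph $H$ has $O(nrR)$ edges. The factors of
$W$ occupy $O(nR)$ words and are erased when the level is finished. One row
of $W$, or one vector $\xi$, also occupies $O(nR)$ words
(Appendix~\ref{app:precision}), and only a constant number of them are held
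at once. The total is $O(nrR)=O(n\log^3n)$ words.

All computations in memory take polynomial time. For the final flow, split
the vertices of $H$ and use shortest augmenting paths, which needs space
linear in the size of $H$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Lemma~\ref{lem:accuracy} with these resource bounds.
Appendix~\ref{app:precision} shows that they hold with words of
$O(\log n)$ bits. No step uses randomness.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:menger}]
One pass finds the neighborhoods $S$ of $s$ and $T$ of $t$. Apply
Theorem~\ref{thm:main} to $G-\{s,t\}$ with unit capacities; the case of
fewer than two remaining vertices is trivial. The integral flow decomposes
into vertex-disjoint $S$--$T$ paths, and each extends to an $s$--$t$ path.
Every $S$--$T$ cut of this graph separates $s$ from $t$.
\end{proof}

\subsection{Limitations and open questions}
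Our pass count is subpolynomial but not polylogarithmic. A level can double
the length of quotient paths, and shrinking the top set by a factor
$\Lambda$ costs a power of $\Lambda$ in passes. Balancing these two effects
gives $2^{O(\sqrt{\log n})}$. We do not know whether polylogarithmically
many passes suffice for fixed $\eps$. We have not optimized the constant in
the exponent or the power of $1/\eps$.

The theorem concerns one pair of terminal sets and has no edge capacities
or costs. It does not by itself approximate global vertex connectivity.
Theorem~\ref{thm:circulation} holds for digraphs, but the hierarchy relies
on undirected separations, so the method gives no such bound for directed
flows.

\emph{Use of AI tools.}
This manuscript, including its proofs, was produced by an AI system. It has
not been refereed or formally verified.

\appendix
\section{Finite-precision implementation}\label{app:precision}
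Call a number \emph{short} if it is a dyadic rational with $O(\log n)$ bits.
In both uses of Proposition~\ref{prop:hedge}, take the number of steps to
be the least admissible power of two. It is $n^{O(1)}$. The accuracies
$\delta$, $\delta_0$, and $\sigma$ used by the algorithm are short.

\emph{Arc weights.}
Evaluate the exponential of the scaled loss \eqref{eq:record} in floating
point, with $O(\log n)$ bits for the exponent and for the significand. The
normalizing sum has $O(n^2)$ positive terms. Each entry of $p_t$ can
therefore be found to any inverse-polynomial accuracy. Replace it by a
nonnegative short lower bound, on a common grid, with total loss at most
$\tau/2$.

Define $x_t$, $y_t$, and $\pi_t$ from this rounded vector. The identity for
$\Psi(x_t)$ then holds exactly, and Proposition~\ref{prop:hedge} still
gives \eqref{eq:inner}. The counters are integers, so no error accumulates
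in the record.

\emph{Constraint weights.}
In Theorem~\ref{thm:circulation}, round the weights down, with total loss
at most $\tau/2$, so that $\lambda_v$, $q_v^\pm$, and $\mu$ are short. They
still sum to at most one. The argument for a stopping step uses only this
bound and their nonnegativity. The other case is covered by
Proposition~\ref{prop:hedge}.

\emph{Exact steps.}
Cycle cancellation, repair, and route decomposition use only addition,
subtraction, and comparison on a fixed dyadic grid. Averaging divides by a
power of two, and this occurs at two nested levels. Together with the
factor $1-4\sigma$, it leaves all flow amounts short. The prices $y$, the
numbers $\nu$, and the Bellman--Ford labels are short as well. All these
quantities are computed exactly.

\emph{Mixing matrices.}
The weights $\omega_{vw}$ are short and the capacities $\widehat u_v$ are
powers of two. Each matrix $D$ therefore has short entries. Its rows are
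nonnegative and sum to one. An entry of a product of at most $R$ such
matrices, or of its product with a sign vector, has $O(R\log n)$ bits. Thus
$z_v$, $\xi$, and $\Phi$ are computed exactly, with $O(R)$ words per entry.

In Lemma~\ref{lem:projection}, process the pairs one at a time and recompute
their rows. Every hyperbolic cosine there is at most $e^{\sqrt{Kn}}$. The
required additive accuracy is reached with a constant number of registers
of $O(\sqrt{n\log n})$ bits, which is within the memory bound.

\end{document}
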